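\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ws}{\mathcal{W}^{s}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\el}{\mathbf{l}}

\title{H\'enon maps with nowhere laminated Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a complex H\'enon map, $K^{+}$ the set of points with bounded forward orbit, and $J^{+}=\partial K^{+}$. Almost every point of $J^{+}$, for the Green current, lies on a holomorphic disc in $J^{+}$. We show that the topological counterpart of this fact is false. There is an open set of H\'enon maps in which, for Lebesgue almost every parameter, a generic point of $J^{+}$ lies on no holomorphic disc in $K^{+}$, and $J^{+}$ is not laminated near any of its points. The same holds for every map with a homoclinic tangency whose multipliers generate a dense subgroup of $\C^{*}$, and for a generic map in the moderately dissipative bifurcation locus, in every degree. In particular, the Julia set of a dissipative polynomial automorphism of $\C^{2}$ need not be filled with Fatou discs.
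\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

By a H\'enon map we mean a finite composition $f$ of automorphisms of $\C^{2}$ of the form
\[
f_{P,\delta}(x,y)=(y,\,P(y)-\delta x),\qquad \delta\neq 0,
\]
where $P$ is a polynomial of degree at least two. We write $K^{+}$ and $K^{-}$ for the sets of points whose forward, respectively backward, orbit is bounded, and $J^{\pm}=\partial K^{\pm}$ for the Julia sets. The Jacobian of $f$ is constant, and $f$ is called dissipative if it has modulus less than one. A \emph{disc in $K^{+}$ through $z$} is a non-constant holomorphic map $\varphi:\D\to K^{+}$ with $\varphi(0)=z$. Up to restriction, these are the Fatou discs through $z\in K^{+}$, that is, the discs on which the iterates of $f$ form a normal family.

When $f$ is hyperbolic, $J^{+}$ is laminated by stable manifolds \cite{BS1}. A lamination also exists for certain semi-parabolic maps, by Radu and Tanase \cite{RT}, and for sufficiently dissipative maps with a dominated splitting, by Lyubich and Peters \cite{LP}. For an arbitrary H\'enon map, Bedford and Smillie \cite{BS2} proved that the stable manifold of each saddle is dense in $J^{+}$. Bedford, Lyubich and Smillie \cite{BLS} proved that the Green current $\mu^{+}$, whose support is $J^{+}$, is laminar. Hence discs pass through a dense subset of $J^{+}$ of full measure.

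It is natural to ask whether they pass through every point, apart from evident exceptions such as the repelling cycles of a volume expanding map. The question whether a Julia set is filled with Fatou discs arises from the hierarchy of Julia sets of Forn{\ae}ss and Sibony \cite{FS}. For endomorphisms of $\Pp^{2}$ it was answered in the negative by Dujardin \cite{Du1}, with examples whose Green current is not laminar. By \cite{BLS}, no example of that kind exists among H\'enon maps, and to our knowledge the question has remained open for them. A closely related problem of Bedford \cite[Questions 9--11]{B} asks when $J^{+}$ carries a lamination, and how badly the invariant foliations of the Fatou set can fold near $J^{+}$.

We answer the question on Fatou discs in the negative, for a set of H\'enon maps of positive measure. At most of their points, the Julia sets of these maps have no analytic structure, like the polynomial hulls of Wermer \cite{W}.

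\begin{thm}[\textbf{Absence of discs}]\label{thm:main}
Let $\delta_{0}\in\C^{*}$. For every sufficiently large $d$ there is an open set $\mathcal{U}$ of pairs $(P,\delta)$ with $\deg P=d$, meeting $\{\delta=\delta_{0}\}$, such that for Lebesgue almost every $(P,\delta)\in\mathcal{U}$ the map $f_{P,\delta}$ has the following properties.
\begin{itemize}
\item[(a)] The points of $J^{+}$ which lie on a disc in $K^{+}$ form a meagre subset of $J^{+}$.
\item[(b)] The set $J^{+}$ is not laminated near any of its points.
\end{itemize}
The same holds for $J^{-}$ and $K^{-}$.
\end{thm}

Both properties come from the folding of stable manifolds. Let $\Ws$ be the union of the stable manifolds of all saddle periodic points. We say that $J^{+}$ is \emph{densely folded} if the set
\[
\{(z,T_{z}\Ws)\ :\ z\in\Ws\}
\]
is dense in $J^{+}\times\Pp^{1}$. We say that $f$ is densely folded if this holds both for $f$ and for $f^{-1}$.

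\begin{thm}[\textbf{Dichotomy}]\label{thm:dichotomy}
For every H\'enon map, properties {\rm(a)} and {\rm(b)} are equivalent. They hold whenever $J^{+}$ is densely folded.
\end{thm}

Folds are produced by tangencies. The terms in the next statement are defined in Section \ref{sec:prelim}. We make no assumption on the order of the tangency, on its speed, or on the Jacobian.

\begin{thm}[\textbf{Typical tangencies}]\label{thm:typical}
In a holomorphic family of H\'enon maps, let $\mathcal{T}$ be the set of parameters at which some basic set has a tangency that unfolds in the family. Then every map in $\mathcal{T}$, outside a set of Lebesgue measure zero, is densely folded.
\end{thm}

For tangencies associated with periodic points there is a criterion that applies to an individual map.

\begin{thm}[\textbf{Non-resonant tangencies}]\label{thm:nonres}
Let $p$ and $q$ be saddle periodic points of a H\'enon map $f$, possibly equal, such that $W^{u}(p)$ is tangent to $W^{s}(q)$. If the stable multiplier of $p$ and the unstable multiplier of $q$ generate a dense subgroup of $\C^{*}$, then $f$ is densely folded.
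\end{thm}

Combined with results of Dujardin \cite{Du2} and of Dujardin and Lyubich \cite{DL}, this criterion shows that the phenomenon occurs in every degree, and already for quadratic maps. The bifurcation locus below is the complement of the set of weakly $J^{*}$-stable parameters of \cite{DL}.

\begin{thm}[\textbf{Generic bifurcations}]\label{thm:generic}
Let $X$ be an irreducible component of the space of H\'enon maps of degree $d\geq2$. Densely folded maps are residual in the closure of the set of maps in $X$ with a homoclinic tangency. In the region $|\mathrm{Jac}|<d^{-2}$ they are residual in the bifurcation locus.
\end{thm}

\begin{cor}[\textbf{Fatou components}]\label{cor:fatou}
For any $\mu_{1},\mu_{2}\in\C^{*}$ there is a densely folded H\'enon map with a fixed point of multipliers $\mu_{1},\mu_{2}$. In particular:
\begin{itemize}
\item[(i)] there is a Fatou--Bieberbach domain $\Omega\subset\C^{2}$ such that a generic point of $\partial\Omega$ lies on no disc in $\overline{\Omega}$;
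\item[(ii)] among dissipative maps with a semi-parabolic fixed point, $J^{+}$ is laminated everywhere for some maps and nowhere for others.
\end{itemize}
\end{cor}

\begin{remark}
The support of a uniformly laminar current is a union of discs. Hence the Green current of a densely folded map is laminar, but it is not uniformly laminar near any point of its support.
\end{remark}

\begin{remark}
Bedford \cite{B} considers the strong stable foliation of a basin, and the foliation of $\C^{2}\setminus K^{+}$ along whose leaves the Green function is constant. He asks when the leaves are locally proper, with locally bounded area, at points of $J^{+}$. For a densely folded map this fails at every point of $J^{+}$. Indeed, if it held in a ball, Bishop's compactness theorem would give an analytic curve in $K^{+}$ through each point of $J^{+}$ in that ball.
\end{remark}

We now describe the proofs and their sources. In Section \ref{sec:discs} we show that if discs pass through a non-meagre set, then on some open set the stable manifolds are branched covers of bounded degree. Near a piece of maximal degree no new branching can appear, so $J^{+}$ is laminated there. The study of bounded folding goes back to Bedford and Smillie \cite{BS8}, and the passage from uniform graphs to a lamination is as in \cite{BD}.

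In Sections \ref{sec:graph}--\ref{sec:perturb} we iterate a small family of parallel complex line segments until it reaches a tangency, and we make one of them touch a stable manifold. For Theorem \ref{thm:nonres} we match two scales by means of the multipliers. This is the mechanism behind the moduli of stability of Palis \cite{P}, used for H\'enon maps by Buzzard \cite{Bu2} and Dujardin \cite{Du2}. For Theorem \ref{thm:typical} we move the parameter instead. The point is that a prescribed fold appears for a definite proportion of the parameters at arbitrarily small scales. The perturbed maps need not have a tangency themselves, so Lebesgue's density theorem applies directly.

Finally, Section \ref{sec:open} provides an open set of maps with tangencies. Robust tangencies for polynomial automorphisms, and the use of Runge approximation to obtain them, are due to Buzzard \cite{Bu1}. We give a direct construction because we need each tangency to unfold, and we want to prescribe the Jacobian and a fixed point. The induction used there is a simple case of the recurrent set method of Moreira and Yoccoz \cite{MY}.

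\section{Preliminaries}\label{sec:prelim}

We write $\D_{r}=\{|x|<r\}$ and $\D=\D_{1}$. The inverse of a H\'enon map is linearly conjugate to a H\'enon map, so each statement about $J^{+}$ has a counterpart for $J^{-}$. Replacing $f$ by an iterate changes none of $K^{\pm}$, $J^{\pm}$, $\Ws$. We use the following known facts.
\begin{itemize}
\item[(F1)] The set $K^{+}$ is closed, and the forward orbit of a bounded subset of $K^{+}$ is bounded \cite{FM, BS1}.
\item[(F2)] For each saddle periodic point $p$, the stable manifold $W^{s}(p)$ is an injectively immersed copy of $\C$ whose closure is $J^{+}$. The basin of an attracting fixed point is biholomorphic to $\C^{2}$ and has boundary $J^{+}$ \cite{BS2}.
\item[(F3)] Each saddle has a transverse homoclinic point \cite{BLS}.
\item[(F4)] The stable manifold of a saddle and the unstable manifold of a saddle have no open piece in common \cite{U}.
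\end{itemize}

We say that $J^{+}$ is \emph{laminated near $z$} if, in a neighborhood of $z$ and in suitable affine coordinates, it agrees with a union of pairwise disjoint, uniformly bounded holomorphic graphs over a disc. By the $\lambda$-lemma this is equivalent to the usual definition by flow boxes.

A \emph{basic set} is a compact invariant hyperbolic set $\Lambda$ of saddle type in which periodic points are dense. We do not require transitivity. Let $(f_{\lambda})$ be a holomorphic family of H\'enon maps and let $\Lambda$ be a basic set of $f_{\lambda_{0}}$. For $\lambda$ near $\lambda_{0}$, the points $a\in\Lambda$ have continuations $a(\lambda)$, which form a basic set of $f_{\lambda}$. Their local stable and unstable manifolds are holomorphic graphs of uniform size, which depend continuously on $a$ and holomorphically on $\lambda$. We refer to \cite{Sh, J} for these facts, and we also use the inclination lemma.

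\begin{defn}
A \emph{tangency} of $\Lambda$ is an isolated, non-transverse intersection point $\tau$ of a germ of $W^{u}(a)$ and a germ of $W^{s}(b)$, where $a,b\in\Lambda$. It \emph{unfolds} if there are parameters arbitrarily close to $\lambda_{0}$ for which the continued germs have no non-transverse intersection near $\tau$.
\end{defn}

For open sets $U\subset\C^{2}$ and $V\subset\Pp^{1}$, put
\begin{equation}\label{eq:G}
G(U,V)=\{\lambda\ :\ \text{there is } z\in U\cap\Ws_{\lambda}\ \text{with}\ T_{z}\Ws_{\lambda}\in V\}.
\end{equation}
This set is open, because compact pieces of stable manifolds of saddles move continuously in the $C^{1}$ topology. By (F2), $G(U,\Pp^{1})$ is the set of $\lambda$ for which $U$ meets $J^{+}_{\lambda}$.

\begin{lemma}\label{lemma:Gdelta}
In a holomorphic family, the densely folded maps form a $G_{\delta}$ set.
\end{lemma}
\begin{proof}
Let $U$ and $V\neq\emptyset$ run through countable bases. The set $J^{+}_{\lambda}$ is densely folded if and only if, for each pair, $\lambda$ belongs to $G(U,V)$ or to the complement of $G(U,\Pp^{1})$. The union of an open set and a closed set is a $G_{\delta}$. The same applies to $J^{-}_{\lambda}$.
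\end{proof}

\section{Holomorphic discs in $K^{+}$}\label{sec:discs}

In this section $f$ is an arbitrary H\'enon map.

\begin{lemma}\label{lemma:inside}
Let $\varphi:\D\to K^{+}$ be holomorphic, with $\varphi(0)\in W^{s}(p)$ for a saddle $p$. Then $\varphi$ is a holomorphic map into the Riemann surface $W^{s}(p)$.
\end{lemma}
\begin{proof}
We may assume that $p$ is fixed. Choose a neighborhood $N$ of $p$ such that every point whose forward orbit stays in $N$ belongs to $W^{s}_{loc}(p)$. By (F1) the maps $f^{n}\circ\varphi$ are locally uniformly bounded, hence equicontinuous at $0$. So there is $r>0$ such that $f^{n}\circ\varphi(\D_{r})\subset N$ for all large $n$. It follows that $f^{n}\circ\varphi\to p$ on $\D_{r}$, and by Vitali's theorem locally uniformly on $\D$. Therefore each compact subset of $\D$ is sent into $W^{s}_{loc}(p)$ by some $f^{n}\circ\varphi$.
\end{proof}

\begin{prop}\label{prop:graphs}
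Suppose that the points of $J^{+}$ which lie on a disc in $K^{+}$ form a non-meagre subset of $J^{+}$. Then there are affine coordinates $(x,y)$, a disc $\Delta\subset\C$, and an open set $U'$ meeting $J^{+}$, with $x(U')\Subset\Delta$, such that $\Ws\cap U'$ is covered by uniformly bounded holomorphic graphs over $\Delta$, each contained in the stable manifold of a saddle.
\end{prop}
\begin{proof}
\textbf{Step 1: a compact family of discs.} Let $\varphi_{0}$ be a disc in $K^{+}$. Choose affine coordinates centered at $\varphi_{0}(0)$ such that $x\circ\varphi_{0}$ is not constant. Choose $0<r<r'<1$ and $\epsilon>0$ such that $|x\circ\varphi_{0}|>2\epsilon$ on $\partial\D_{r}$. Let $\mathcal{N}$ be the set of holomorphic maps $\varphi:\D_{r'}\to K^{+}$ for which both coordinates of $\varphi-\varphi_{0}$ are bounded by $\epsilon/2$. By Montel's theorem $\mathcal{N}$ is compact, and so is $E=\{\varphi(0):\varphi\in\mathcal{N}\}$.

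Every disc close to $\varphi_{0}$ restricts to an element of $\mathcal{N}$, and the space of discs is separable and metrizable. Hence countably many such sets $E$ contain all the points which lie on a disc. By hypothesis, one of them contains $U\cap J^{+}$ for some open set $U$ meeting $J^{+}$. We fix the corresponding family $\mathcal{N}$ and its coordinates.

\textbf{Step 2: bounded degree.} Let $m$ be the number of zeros of $x\circ\varphi_{0}$ in $\D_{r}$. For $\varphi\in\mathcal{N}$, let $\Omega_{\varphi}$ be the component of $\{\zeta\in\D_{r}:|x\circ\varphi(\zeta)|<\epsilon\}$ which contains $0$. By Rouch\'e's theorem, $x\circ\varphi:\Omega_{\varphi}\to\D_{\epsilon}$ is proper of degree at most $m$.

Let $z\in U\cap W^{s}(p)$ for a saddle $p$. Denote by $\Sigma_{z}$ the component containing $z$ of the set $\{|x|<\epsilon\}$ in the Riemann surface $W^{s}(p)$. Take any $\varphi\in\mathcal{N}$ with $\varphi(0)=z$. By Lemma \ref{lemma:inside}, $\varphi$ maps $\Omega_{\varphi}$ holomorphically to $\Sigma_{z}$. This map is proper because $x\circ\varphi$ is proper, so
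\begin{equation}\label{eq:onto}
\varphi(\Omega_{\varphi})=\Sigma_{z}.
\end{equation}
Thus the surfaces $\Sigma_{z}$ lie in a fixed bounded set, and $x:\Sigma_{z}\to\D_{\epsilon}$ is proper of degree at most $m$.

\textbf{Step 3: a piece of maximal degree.} Choose $z\in U\cap\Ws$ for which this degree takes its largest value $m_{0}$. After moving $z$ slightly inside $\Sigma_{z}$, we may assume that $x(z)$ is not a critical value of $x|_{\Sigma_{z}}$. We claim that there are a neighborhood $U'\subset U$ of $z$ and a disc $\Delta\subset\D_{\epsilon}$ around $x(z)$ such that $x|_{\Sigma_{z'}}$ has no critical value in $\Delta$, for any $z'\in U'\cap\Ws$.

Otherwise there are points $z_{n}\to z$ in $\Ws$ and critical values $c_{n}\to x(z)$ of $x|_{\Sigma_{z_{n}}}$. Take $\varphi_{n}\in\mathcal{N}$ with $\varphi_{n}(0)=z_{n}$. Along a subsequence, $\varphi_{n}\to\varphi\in\mathcal{N}$, with $\varphi(0)=z$. By \eqref{eq:onto}, the $m_{0}$ distinct points of $\Sigma_{z}$ above $x(z)$ can be written as $\varphi(\zeta_{i})$, with $\zeta_{i}\in\Omega_{\varphi}$. A connected compact neighborhood of $\{0,\zeta_{1},\dots,\zeta_{m_{0}}\}$ in $\Omega_{\varphi}$ is contained in $\Omega_{\varphi_{n}}$ for large $n$. By Hurwitz's theorem there are points $\zeta_{i,n}\to\zeta_{i}$ with $x\circ\varphi_{n}(\zeta_{i,n})=c_{n}$. So $\Sigma_{z_{n}}$ has $m_{0}$ distinct points above $c_{n}$. Its degree is at most $m_{0}$, hence $c_{n}$ is not a critical value. This contradiction proves the claim.

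Each $\Sigma_{z'}$ with $z'\in U'\cap\Ws$ therefore splits into graphs over $\Delta$. It remains to shrink $U'$ so that $x(U')\Subset\Delta$.
\end{proof}

\section{The graph transform along a hyperbolic orbit}\label{sec:graph}

Let $\Lambda$ be a basic set of $f=f_{\lambda_{0}}$. We pass to an iterate, so that $Df$ strictly expands the unstable lines and strictly contracts the stable lines of $\Lambda$. Let $\psi^{u}_{a,\lambda}$ and $\psi^{s}_{a,\lambda}$ parametrize the local manifolds of $a(\lambda)$ as graphs over the unstable and stable lines at $a$, with value $a(\lambda)$ at the origin. For small $\epsilon>0$ we use the charts
\[
\chi_{a,\lambda}(x,y)=\psi^{u}_{a,\lambda}(\epsilon x)+\psi^{s}_{a,\lambda}(\epsilon y)-a(\lambda).
\]
They send the horizontal axis into $W^{u}(a(\lambda))$ and the vertical axis into $W^{s}(a(\lambda))$. On $\D_{2}\times\D_{2}$ we thus have
\begin{equation}\label{eq:F}
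F_{a,\lambda}(x,y):=\chi_{f(a),\lambda}^{-1}\circ f_{\lambda}\circ\chi_{a,\lambda}(x,y)=\left(u_{a}(\lambda)\,x\,e^{A},\ s_{a}(\lambda)\,y\,e^{B}\right).
\end{equation}
Here $A$ and $B$ are holomorphic in $(x,y,\lambda)$ and vanish at $x=y=0$. Their $C^{1}$ norms in $(x,y)$ are $O(\epsilon)$, uniformly in $a$ and $\lambda$. The functions $s_{a}$ are uniformly bounded away from zero. For $\epsilon$ small and $\lambda$ near $\lambda_{0}$, there is $\theta<1$ such that $|s_{a}e^{B}|\leq\theta$ and $|u_{a}e^{A}|\geq1/\theta$.

We call a holomorphic function $g:\D\to\D$, and also its graph, \emph{admissible} if $|g'|\leq1$. For small $\epsilon$, the part over $\D$ of the image of an admissible graph under $F_{a,\lambda}$ is again admissible. We call it the \emph{transform} of $g$. It depends holomorphically on any parameters on which $g$ and $F_{a,\lambda}$ do.

Fix $a\in\Lambda$, and put
\[
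a_{-n}=f^{-n}(a),\qquad \rho_{n}(\lambda)=\prod_{j=1}^{n}s_{a_{-j}}(\lambda).
\]
Let $(x_{j},y_{j})_{0\leq j\leq n}$ be an orbit which stays in $\D\times\D$ in the charts at $a_{-n},\dots,a_{0}$. Then $|x_{j}|\leq\theta^{n-j}$ and $|y_{j}|\leq\theta^{j}$. Writing $B_{j}$ for the value of $B$ at the $j$-th step, we get
\begin{equation}\label{eq:product}
y_{n}=\rho_{n}(\lambda)\,y_{0}\,\exp\sum_{j<n}B_{j},\qquad |B_{j}|\leq C\left(\theta^{j}+\theta^{n-j}\right).
\end{equation}

\begin{lemma}\label{lemma:fixed}
Suppose that $a$ is a fixed point with stable multiplier $s$, and that $\lambda=\lambda_{0}$. Let $g_{n}$ be the $n$-th transform of an admissible function $g$. Then $s^{-n}g_{n}$ converges locally uniformly on $\D$. If $g(0)\neq0$, the limit has no zeros.
\end{lemma}
\begin{proof}
Fix $x\in\D$ and consider the orbit which starts on the graph of $g$ and has $x_{n}=x$. For fixed $j$, as $n\to\infty$,
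\[
(x_{j},y_{j})\to F^{j}(0,g(0)),\qquad (x_{n-j},y_{n-j})\to F^{-j}(x,0).
\]
By the bound in \eqref{eq:product}, the sum $\sum B_{j}$ converges to a finite number $b(x)$, and $s^{-n}g_{n}(x)\to g(0)e^{b(x)}$. The functions $s^{-n}g_{n}$ are uniformly bounded, so the convergence is locally uniform.
\end{proof}

We now follow a family of parallel segments along the past of $a$.

\begin{prop}[\textbf{Rescaled graphs}]\label{prop:rescaled}
Let $U\subset\C^{2}$ be an open set meeting $J^{+}_{\lambda_{0}}$, and let $V\subset\Pp^{1}$ be open and non-empty. There are affine discs $L_{t}\subset U$, for $t\in\D$, with a common direction in $V$, an integer $N$, and an infinite set $I\subset\mathbb{N}$, with the following properties.
\begin{itemize}
\item[(i)] For $n\in I$ and $\lambda$ in a fixed neighborhood of $\lambda_{0}$, the curve $f_{\lambda}^{N+n}(L_{t})$ contains, in the chart $\chi_{a,\lambda}$, an admissible graph $y=g_{n}(x,t,\lambda)$, where $g_{n}$ is holomorphic in all variables.
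\item[(ii)] The functions $g_{n}/\rho_{n}$ converge locally uniformly along $I$ to a function $\Psi(x,t,\lambda)$. For each $x\in\D$, the map $t\mapsto\Psi(x,t,\lambda_{0})$ is injective.
\end{itemize}
If $\Lambda=\{a\}$ and the family is constant, we can take $I=\mathbb{N}$.
\end{prop}
\begin{proof}
Along an infinite set $I$, the points $a_{-n}$ converge to some $a_{\infty}\in\Lambda$, and the charts $\chi_{a_{-n},\lambda}$ converge to charts $\chi_{\lambda}$ at $a_{\infty}$. Choose a periodic point $p\in\Lambda$ so close to $a_{\infty}$ that $W^{u}(p)$ contains, in the chart $\chi_{\lambda_{0}}$, a graph over $\D_{3/2}$ with values and slope less than $1/4$.

By (F2) there is a point $z\in U\cap W^{s}(p)$. Choose independent vectors $v$ and $w$ such that the direction of $v$ belongs to $V$ and is transverse to $W^{s}(p)$ at $z$. Put
\[
L_{t}=\{z+tw+\xi v\ :\ \xi\in\D\}.
\]
These discs are pairwise disjoint, and they lie in $U$ if $v$ and $w$ are short. By the inclination lemma, there is $N$ such that $f^{N}(L_{0})$ contains, in the chart $\chi_{\lambda_{0}}$, a graph over $\D_{5/4}$ with values and slope less than $1/2$.

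Now shorten $w$, restrict $\lambda$, and remove finitely many elements from $I$. Then $f_{\lambda}^{N}(L_{t})$ contains, in the chart $\chi_{a_{-n},\lambda}$, an admissible graph $\gamma_{n}(x,t,\lambda)$, holomorphic in all variables. These graphs converge to the corresponding graph $\gamma$ in the chart $\chi_{\lambda}$. Since the discs $L_{t}$ are disjoint, $t\mapsto\gamma(0,t,\lambda_{0})$ is injective.

Let $g_{n}$ be the $n$-th transform of $\gamma_{n}$ along $a_{-n},\dots,a_{0}$. This gives (i). By \eqref{eq:product} the functions $g_{n}/\rho_{n}$ are uniformly bounded, so they converge after we reduce $I$.

Let $\lambda=\lambda_{0}$. On the vertical axis, the composition of the $n$ maps \eqref{eq:F}, divided by $\rho_{n}$, is a univalent function $S_{n}$ on $\D$ with $S_{n}(0)=0$ and $S_{n}'(0)=1$. Every limit of the $S_{n}$ is univalent, and
\[
g_{n}(0,t,\lambda_{0})/\rho_{n}=S_{n}(\gamma_{n}(0,t,\lambda_{0})).
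\]
Hence $t\mapsto\Psi(0,t,\lambda_{0})$ is injective. For $t\neq t'$, the function $g_{n}(\cdot,t,\lambda_{0})-g_{n}(\cdot,t',\lambda_{0})$ has no zeros. Its rescaled limit does not vanish at $x=0$, so by Hurwitz's theorem it vanishes nowhere. This proves (ii).

If $\Lambda=\{a\}$, all the charts coincide and $\gamma_{n}=\gamma$. The whole sequence then converges, by Lemma \ref{lemma:fixed} and Vitali's theorem.
\end{proof}

\section{Folds near a tangency}\label{sec:folds}

We first give a condition under which one of the graphs of Proposition \ref{prop:rescaled} touches a given curve.

\begin{lemma}[\textbf{Touching lemma}]\label{lemma:touch}
Let $\sigma_{n}\to\sigma$ be holomorphic functions converging uniformly near $x_{0}\in\D$, where $\sigma$ has a zero of finite order $h\geq2$. Let $x_{n}\to x_{0}$ be critical points of $\sigma_{n}$. Let $\Psi_{n}\to\Psi$ be holomorphic functions converging locally uniformly on $\D\times\D$, with $\Psi(x_{0},\cdot)$ non-constant. Let $\rho_{n}\to0$ be non-zero numbers such that
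\[
\sigma_{n}(x_{n})/\rho_{n}\longrightarrow\Psi(x_{0},t_{0})\quad\text{for some } t_{0}\in\D.
\]
Then, for infinitely many $n$, there is $t\in\D$ such that the graph of $\rho_{n}\Psi_{n}(\cdot,t)$ is tangent to the graph of $\sigma_{n}$.
\end{lemma}
\begin{proof}
Let $c_{j,n}$ be the Taylor coefficients of $\sigma_{n}$ at $x_{n}$. Then $c_{1,n}=0$, and $c_{h,n}$ has a non-zero limit. Define $\eta_{n}>0$ by
\[
\sum_{j=2}^{h}|c_{j,n}|\,\eta_{n}^{j}=|\rho_{n}|.
\]
We have $\eta_{n}^{h}=O(|\rho_{n}|)$, so $\eta_{n}\to0$ and $\eta_{n}^{h+1}/\rho_{n}\to0$. Along a subsequence, the functions $\sigma_{n}(x_{n}+\eta_{n}\zeta)/\rho_{n}$ therefore converge locally uniformly on $\C$ to a non-constant polynomial $Q$, with $Q(0)=\Psi(x_{0},t_{0})$ and $Q'(0)=0$. Hence
\[
H_{n}(\zeta,t):=\frac{\sigma_{n}(x_{n}+\eta_{n}\zeta)}{\rho_{n}}-\Psi_{n}(x_{n}+\eta_{n}\zeta,t)
\]
converges to $H(\zeta,t)=Q(\zeta)-\Psi(x_{0},t)$. The map $(H,\partial_{\zeta}H)$ has an isolated zero at $(0,t_{0})$. An isolated zero of a holomorphic map between domains of $\C^{2}$ persists under small perturbations. So $(H_{n},\partial_{\zeta}H_{n})$ has a zero for large $n$ in the subsequence, and such a zero is a tangency.
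\end{proof}

\begin{prop}\label{prop:nonres}
Let $p$ and $q$ be saddle fixed points such that $W^{u}(p)$ is tangent to $W^{s}(q)$. Let $s$ be the stable multiplier of $p$ and $u$ the unstable multiplier of $q$. If $s$ and $u$ generate a dense subgroup of $\C^{*}$, then $J^{+}$ is densely folded.
\end{prop}
\begin{proof}
After iterating backward, we may assume that the tangency point is $(x_{0},0)$ in the chart $\chi$ at $p$, with $x_{0}\in\D$. The tangent germ of $W^{s}(q)$ is a graph $y=\sigma(x)$. By (F4), $\sigma$ has a zero of finite order $h\geq2$ at $x_{0}$.

We first construct pieces of $W^{s}(q)$ which accumulate on this germ. Let $\chi'$ be the chart at $q$ for the map $f^{-1}$, so that its horizontal axis lies in $W^{s}(q)$. By (F3) and the inclination lemma, $W^{s}(q)$ contains an admissible graph $\gamma$ in this chart with $\gamma(0)\neq0$. Its transforms $\gamma_{m}$ under $f^{-1}$ lie in $W^{s}(q)$. By Lemma \ref{lemma:fixed}, $u^{m}\gamma_{m}$ converges to a function without zeros.

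For a fixed large $k$, the map $(X,Y)=\chi'^{-1}\circ f^{k}\circ\chi$ is biholomorphic near $(x_{0},0)$ and sends the graph of $\sigma$ into $\D\times\{0\}$. Thus $Y=(y-\sigma(x))E(x,y)$, where $E$ does not vanish. For large $m$, the curve $Y=\gamma_{m}(X)$ is a graph $y=\sigma_{m}(x)$ over a fixed neighborhood of $x_{0}$. It is contained in $W^{s}(q)$, and $\sigma_{m}-\sigma=\gamma_{m}(X)/E$ along it. Hence $u^{m}(\sigma_{m}-\sigma)$ converges uniformly near $x_{0}$ to a function $c(x)$ with $c(x_{0})\neq0$.

By Hurwitz's theorem, $\sigma_{m}$ has a critical point $x_{m}\to x_{0}$. At this point $\sigma'(x_{m})=O(|u|^{-m})$. Since $\sigma/\sigma'$ vanishes at $x_{0}$, we get $\sigma(x_{m})=o(|u|^{-m})$. Therefore
\begin{equation}\label{eq:critvalue}
u^{m}\sigma_{m}(x_{m})\longrightarrow c(x_{0}).
\end{equation}

Now let $U$ and $V$ be as in Proposition \ref{prop:rescaled}, which we apply with $\Lambda=\{p\}$, $\rho_{n}=s^{n}$ and $I=\mathbb{N}$. Choose $t_{0}$ such that $w_{0}=\Psi(x_{0},t_{0})\neq0$. The class of $s$ generates a dense subgroup of the compact group $\C^{*}/u^{\Z}$, so every tail of the sequence $(s^{n})_{n\geq0}$ is dense in that group. Hence there are integers $n_{j}\to\infty$ and $m_{j}$ such that
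\[
s^{n_{j}}u^{m_{j}}\longrightarrow c(x_{0})/w_{0}.
\]
Necessarily $m_{j}\to\infty$, and \eqref{eq:critvalue} gives $\sigma_{m_{j}}(x_{m_{j}})/s^{n_{j}}\to w_{0}$. By Lemma \ref{lemma:touch}, some curve $f^{N+n}(L_{t})$ is tangent to $W^{s}(q)$. So $L_{t}$ itself is tangent to $W^{s}(q)$, at a point of $U$ and with a direction in $V$.
\end{proof}

\section{Folds under perturbation}\label{sec:perturb}

In the previous section the multipliers placed the critical value at the required position. Here the parameter does so.

\begin{prop}[\textbf{Positive proportion}]\label{prop:proportion}
Let $(f_{\lambda})_{\lambda\in\D}$ be a holomorphic family in which a basic set $\Lambda$ of $f_{0}$ has a tangency that unfolds. Let $U$ be an open set meeting $J^{+}_{0}$, and let $V\subset\Pp^{1}$ be open and non-empty. Then
\[
\limsup_{r\to0}\frac{\mathrm{Area}(G(U,V)\cap\D_{r})}{\mathrm{Area}(\D_{r})}>0.
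\]
\end{prop}
\begin{proof}
After iterating backward, we may assume that the tangency between $W^{u}(a)$ and $W^{s}(b)$ is the point $(x_{0},0)$ of the chart $\chi_{a,0}$, with $x_{0}\in\D$. In the chart $\chi_{a,\lambda}$, the unstable germ is the horizontal axis and the stable germ is a graph $y=\sigma_{\lambda}(x)$, holomorphic in $(x,\lambda)$. The function $\sigma_{0}$ has a zero of finite order $h\geq2$ at $x_{0}$.

The curve $\partial_{x}\sigma_{\lambda}(x)=0$ passes through $(x_{0},0)$ and does not contain the line $\lambda=0$. Parametrize one of its branches by $\lambda=\nu^{l}$, $x=x(\nu)$. The critical value $\sigma_{\nu^{l}}(x(\nu))$ vanishes at $\nu=0$. It does not vanish identically, because the tangency unfolds. So
\begin{equation}\label{eq:puiseux}
\sigma_{\nu^{l}}(x(\nu))=c\,\nu^{k}(1+O(\nu)),\qquad c\neq0,\quad k\geq1.
\end{equation}

Apply Proposition \ref{prop:rescaled}. The set $O=\{\Psi(x_{0},t,0):t\in\D\}$ is open, so there is a closed disc $Z\subset\C$ such that $c\zeta^{k}\in O$ for all $\zeta\in Z$. Choose $r_{n}\in\C$ with $r_{n}^{k}=\rho_{n}(0)$. We claim that for all large $n\in I$,
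\begin{equation}\label{eq:window}
\{(r_{n}\zeta)^{l}\ :\ \zeta\in Z\}\subset G(U,V).
\end{equation}
The sets on the left are the images of one bounded set of positive area under multiplication by $r_{n}^{l}\to0$. So the claim implies the proposition.

Suppose that \eqref{eq:window} fails. Then along a subsequence of $I$ there are points $\zeta_{n}\to\zeta$ in $Z$ such that $\lambda_{n}=(r_{n}\zeta_{n})^{l}$ does not belong to $G(U,V)$. The logarithmic derivatives of the functions $s_{a_{-j}}$ are uniformly bounded near $0$, and $\lambda_{n}\to0$ exponentially fast. Hence
\[
\rho_{n}(\lambda_{n})/\rho_{n}(0)=e^{O(n|\lambda_{n}|)}\longrightarrow1.
\]
Together with \eqref{eq:puiseux}, this gives
\[
\sigma_{\lambda_{n}}(x(r_{n}\zeta_{n}))/\rho_{n}(\lambda_{n})\longrightarrow c\zeta^{k}\in O.
\]
We can thus apply Lemma \ref{lemma:touch} to $\sigma_{\lambda_{n}}$ and $\Psi_{n}=g_{n}(\cdot,\cdot,\lambda_{n})/\rho_{n}(\lambda_{n})$. For some $n$ and $t$, the curve $f_{\lambda_{n}}^{N+n}(L_{t})$ is tangent to $W^{s}(b(\lambda_{n}))$. So $L_{t}$ is tangent to the stable manifold of a point of the continued basic set. Periodic points are dense in that set, so compact pieces of this manifold are $C^{1}$ limits of pieces of $\Ws_{\lambda_{n}}$. As $U$ and $V$ are open, $\lambda_{n}\in G(U,V)$. This is a contradiction.
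\end{proof}

\section{Construction of an open set of tangencies}\label{sec:open}

Fix $\delta_{0}\in\C^{*}$ and let $M$ be large. In this section, the letter $C$ and the symbol $O(\cdot)$ refer to constants which depend only on $\delta_{0}$.

Put $R=2+|\delta_{0}|$ and $C_{1}=2R\max(1,1/|\delta_{0}|)$. We choose finitely many \emph{letters} $k$. Each has a center $c_{k}$, a disc $\Delta_{k}$ of radius $C_{1}/M$ around $c_{k}$, and a slope
\[
m_{k}\in\{M,\ 4M,\ \delta_{0}M,\ 4\delta_{0}M\}.
\]
We require that the doubled discs $2\Delta_{k}$ have disjoint closures contained in $\D_{1/3}$. We also require that every point of $\overline{\D}_{1/4}$ be within $C/M$ of the center of a letter of each of the four slopes. A square grid of mesh $5C_{1}/M$, colored periodically with four colors, provides such letters.

Let $\Delta_{*}$ be the disc of radius $1/4$ around $2/3$. Our model function is
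\[
P_{*}(x)=m_{k}(x-c_{k})\ \text{ on } 2\Delta_{k},\qquad P_{*}(x)=c_{*}+(x-2/3)^{2}\ \text{ on }\Delta_{*}.
\]
The constant $c_{*}$ will be chosen later, and no estimate depends on it. We consider pairs $(P,\delta)$ where $P$ is holomorphic on these discs and $(P,\delta)$ is uniformly close to $(P_{*},\delta_{0})$, with a tolerance depending on $M$. In particular $|\delta/\delta_{0}-1|\leq1/M$, and $P$ is injective on $\Delta_{k}$, with an inverse branch $q_{k}:\D_{R}\to\Delta_{k}$ satisfying
\begin{equation}\label{eq:qk}
|m_{k}q_{k}'-1|\leq M^{-1},\qquad |q_{k}''|\leq M^{-2}.
\end{equation}

Let $\mathcal{G}$ be the convex set of holomorphic functions on $\D$ with $|g|\leq1/2$ and $|g'|\leq1$, with the sup norm. Define $\tilde g=\Gamma_{k}^{\pm}g$ by
\begin{equation}\label{eq:Gamma}
\tilde g(x)=q_{k}\big(\alpha x+\beta\,g(\tilde g(x))\big),
\end{equation}
where $(\alpha,\beta)=(1,\delta)$ for $\Gamma_{k}^{-}$ and $(\alpha,\beta)=(\delta,1)$ for $\Gamma_{k}^{+}$. By the contraction principle, $\tilde g$ is well defined and takes its values in $\Delta_{k}$. With $\theta=C/M<1/2$ we have $|\tilde g'|\leq\theta$, and $\Gamma_{k}^{\pm}$ is a $\theta$-contraction of $\mathcal{G}$.

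For a word $\kk=(k_{1},\dots,k_{i})$, put $\Gamma_{\kk}^{\pm}=\Gamma_{k_{1}}^{\pm}\circ\dots\circ\Gamma_{k_{i}}^{\pm}$. We write $\kk k$ for the word obtained by appending the letter $k$. We identify a number $\xi$, with $|\xi|\leq1/2$, with a constant function.

\begin{lemma}[\textbf{Distortion}]\label{lemma:distortion}
For each sign there are numbers $\rho_{\kk}^{\pm}\neq0$ such that, uniformly over all words and all $x\in\D$, $|\xi|<1/2$,
\begin{itemize}
\item[(i)] $\partial_{\xi}(\Gamma_{\kk}^{\pm}\xi)(x)=\rho_{\kk}^{\pm}\,(1+O(1/M))$;
\item[(ii)] $\rho_{\kk k}^{\pm}=\rho_{\kk}^{\pm}\,(\beta/m_{k})\,(1+O(1/M))$, and $\rho^{\pm}_{\emptyset}=1$;
\item[(iii)] $\|\Gamma_{\kk k}^{\pm}0-\Gamma_{\kk}^{\pm}c_{k}\|\leq C|\rho_{\kk}^{\pm}|/M$.
\end{itemize}
\end{lemma}
\begin{proof}
We omit the sign. By \eqref{eq:Gamma}, an infinitesimal variation $\dot g$ of $g$ produces the variation $A_{k}(g,x)\,\dot g(\tilde g(x))$ of $\tilde g(x)$, where
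\[
A_{k}(g,x)=\frac{\beta q_{k}'(w)}{1-\beta q_{k}'(w)\,g'(\tilde g(x))},\qquad w=\alpha x+\beta g(\tilde g(x)).
\]
By \eqref{eq:qk}, $A_{k}=(\beta/m_{k})(1+O(1/M))$. Using also the Cauchy estimates for $g$ on $\D_{1/3}$, we obtain
\begin{equation}\label{eq:A}
\left|\log\frac{A_{k}(g,x)}{A_{k}(\hat g,\hat x)}\right|\leq\frac{C}{M}\left(\|g-\hat g\|+|x-\hat x|\right).
\end{equation}

Put $g_{i}=g$ and $g_{l-1}=\Gamma_{k_{l}}g_{l}$. Put $x_{0}=x$ and $x_{l}=g_{l-1}(x_{l-1})$. The variation of $(\Gamma_{\kk}g)(x)$ is then $\Pi_{\kk}(g,x)\,\dot g(x_{i})$, where
\[
\Pi_{\kk}(g,x)=\prod_{l=1}^{i}A_{k_{l}}(g_{l},x_{l-1}).
\]
For a second pair $(\hat g,\hat x)$ we have
\[
\|g_{l}-\hat g_{l}\|\leq\theta^{i-l},\qquad |x_{l}-\hat x_{l}|\leq\theta|x_{l-1}-\hat x_{l-1}|+\theta^{i-l+1}.
\]
Both sequences have bounded sums. So \eqref{eq:A} gives $\Pi_{\kk}(g,x)=\rho_{\kk}(1+O(1/M))$ for all $g$ and $x$, where $\rho_{\kk}:=\Pi_{\kk}(0,0)$.

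Taking $\dot g=1$ gives (i). The number $\Pi_{\kk k}(0,0)$ is the product of $\Pi_{\kk}(\Gamma_{k}0,0)$ and one factor $A_{k}$, which gives (ii). For (iii), we integrate along the segment from $c_{k}$ to $\Gamma_{k}0$, whose length is at most $C_{1}/M$.
\end{proof}

Let $\phi$ be holomorphic on $\Delta_{*}$ with $|\phi'|\leq1/10$. By Rouch\'e's theorem, $P-\phi$ has exactly one critical point $x_{\phi}$ in $\{|x-2/3|<1/8\}$, and it is simple. Denote the critical value by $v(\phi)$. A variation $\dot\phi$ changes $v$ by $-\dot\phi(x_{\phi})$. In particular, $v$ is $1$-Lipschitz for the sup norm. For two words $\kk$ and $\el$, put
\[
v_{\kk,\el}(\xi,\eta)=v\big(\delta\,\Gamma_{\kk}^{-}\xi+\Gamma_{\el}^{+}\eta\big),\qquad S^{-}=|\delta\rho_{\kk}^{-}|,\qquad S^{+}=|\rho_{\el}^{+}|.
\]
Let $S=\max(S^{-},S^{+})$ and $\varrho=S/\min(S^{-},S^{+})$. We call the pair $(\kk,\el)$ \emph{good} if
\[
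\tfrac12\sqrt M\leq\varrho\leq4\sqrt M\qquad\text{and}\qquad|v_{\kk,\el}(0,0)|\leq S/8.
\]

\begin{lemma}[\textbf{Induction}]\label{lemma:induction}
Let $M$ be large. Given a good pair, one can append a letter to the word with the larger scale so that the new pair is good and the other word has the larger scale.
\end{lemma}
\begin{proof}
Suppose that $S=S^{-}$. By Lemma \ref{lemma:distortion}(i), the derivative of $\xi\mapsto v_{\kk,\el}(\xi,0)$ is $-\delta\rho_{\kk}^{-}(1+O(1/M))$. By Rouch\'e's theorem, this function vanishes at some $\xi_{*}\in\D_{1/4}$.

Put $\kappa=1$ if $\varrho\leq\sqrt{2M}$, and $\kappa=4$ otherwise. Choose a letter $k$ with $m_{k}=\kappa\delta_{0}M$ and $|c_{k}-\xi_{*}|\leq C/M$. By parts (i) and (iii) of Lemma \ref{lemma:distortion},
\[
|v_{\kk k,\el}(0,0)|\leq CS^{-}/M\leq4CS^{+}/\sqrt M\leq S^{+}/8.
\]
By part (ii), the ratio of $S^{+}$ to the new value of $S^{-}$ is $(\kappa M/\varrho)(1+O(1/M))$. Our choice of $\kappa$ puts $\kappa M/\varrho$ between $\sqrt{M/2}$ and $\sqrt{8M}$. So the new pair is good, and its larger scale is $S^{+}$.

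If $S=S^{+}$, we argue in the same way with the variable $\eta$ and the slope $\kappa M$.
\end{proof}

We now fix a large $M$ and start the induction. Choose $i$ such that $\frac34\sqrt M\leq|\delta_{0}|4^{i}<3\sqrt M$. Let $\kk$ consist of $i$ letters of slope $\delta_{0}M$, and let $\el$ consist of $i$ letters of slope $4M$. By Lemma \ref{lemma:distortion}(ii),
\[
S^{-}/S^{+}=|\delta_{0}|4^{i}\,(1+O(i/M)),\qquad i=O(\log M).
\]
Choose $c_{*}$ such that $v_{\kk,\el}(0,0)=0$ for the model $(P_{*},\delta_{0})$. Then $(\kk,\el)$ is good for every $(P,\delta)$ close enough to the model.

\begin{prop}[\textbf{Robust tangency}]\label{prop:robust}
Let $P$ be a polynomial such that $(P,\delta)$ is close enough to $(P_{*},\delta_{0})$. Then $f_{P,\delta}$ has a basic set with a tangency, and this tangency unfolds in the family obtained by adding $\epsilon(x-2)^{2}$ to $P$.
\end{prop}
\begin{proof}
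The orbits of $f_{P,\delta}$ are the sequences of points $(x_{n-1},x_{n})$ with
\[
x_{n+1}+\delta x_{n-1}=P(x_{n}).
\]
Let $\Lambda$ be the union of the orbits for which every $x_{n}$ lies in some disc $\Delta_{k_{n}}$. For these, $x_{n}=q_{k_{n}}(x_{n+1}+\delta x_{n-1})$. By the contraction principle, each bi-infinite sequence of letters determines exactly one such orbit, so $f_{P,\delta}|_{\Lambda}$ is conjugate to a full shift. Since $|P'|\geq M/C$ on the discs $\Delta_{k}$, the standard cone fields show that $\Lambda$ is hyperbolic of saddle type. Thus $\Lambda$ is a basic set.

Apply Lemma \ref{lemma:induction} repeatedly. Both words become infinite, and $S\to0$. The limits $g=\lim\Gamma_{\kk}^{-}0$ and $h=\lim\Gamma_{\el}^{+}0$ exist, and $v(\phi)=0$ for $\phi=\delta g+h$.

By \eqref{eq:Gamma}, the points $(x_{-1},x_{0})=(g(x),x)$, for $x\in\D$, satisfy $x_{-j}\in\Delta_{k_{j}}$ for all $j\geq1$, and their backward orbits approach each other exponentially. So they form a piece of the unstable manifold of a point of $\Lambda$. Likewise, the points $(x_{0},x_{1})=(x,h(x))$ form a piece of the stable manifold of a point of $\Lambda$. The image of the first curve is the graph of $P-\delta g$. As $v(\phi)=0$, it has a quadratic tangency with the graph of $h$.

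Now add $\epsilon Q$ to $P$, where $Q(x)=(x-2)^{2}$. Each $q_{k}$ changes by $O(|\epsilon|/M)$. The transforms are $\theta$-contractions, so the continuation $\phi_{\epsilon}$ of $\phi$, which is given by the same words, satisfies $\|\phi_{\epsilon}-\phi\|\leq C|\epsilon|/M$. The new critical value is
\[
v(\phi_{\epsilon}-\epsilon Q)=\epsilon\,Q(x_{\phi})+O(|\epsilon|/M)+o(|\epsilon|).
\]
Since $|Q(x_{\phi})|\geq1$, it is non-zero for small $\epsilon\neq0$. So the tangency unfolds.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\noindent\textbf{Proof of Theorem \ref{thm:dichotomy}.}
If $J^{+}$ is laminated near a point, then discs cover a non-empty open subset of $J^{+}$, which is not meagre by Baire's theorem. So (a) implies (b).

Suppose that (a) fails, and take the graphs given by Proposition \ref{prop:graphs}. Two of them which meet are open pieces of the same stable manifold, so they coincide. Their limits are uniformly bounded graphs in $J^{+}$. By Hurwitz's theorem these limits are pairwise disjoint or equal, and by (F2) they cover $J^{+}\cap U'$. So (b) fails. Moreover, the Cauchy estimates bound the slope of $\Ws$ on $U'$, so $J^{+}$ is not densely folded.
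\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:typical}.}
We work in a chart of the parameter space, and we fix a countable dense set of directions $w$. Let $U$ and $V\neq\emptyset$ belong to countable bases of $\C^{2}$ and $\Pp^{1}$, and let $E$ be the complement of $G(U,V)$. Let $Z(U,V,w)$ be the set of $\lambda\in E$ which are not points of density one of $E\cap(\lambda+\C w)$ in the line $\lambda+\C w$. This is a Borel set, and it has measure zero by the theorems of Lebesgue and Fubini.

Let $\lambda_{0}\in\mathcal{T}$, and suppose that $J^{+}_{\lambda_{0}}$ is not densely folded. For some pair $(U,V)$, the set $U$ meets $J^{+}_{\lambda_{0}}$ and $\lambda_{0}\notin G(U,V)$. The parameters near $\lambda_{0}$ at which the given tangency survives form an analytic set, defined by the discriminant of a Weierstrass polynomial. This set is proper, since the tangency unfolds. So the tangency unfolds along the line $\lambda_{0}+\C w$ for one of our directions $w$. By Proposition \ref{prop:proportion}, $\lambda_{0}\in Z(U,V,w)$.

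Thus all such parameters lie in a countable union of null sets. The same argument applies to the family of inverses.
\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:main}.}
Let $\ell$ be any affine function of $x$. By Runge's theorem, there are polynomials of the form
\begin{equation}\label{eq:runge}
P(x)=\ell(x)+(x-2)^{2}P_{1}(x)
\end{equation}
arbitrarily close to $P_{*}$ on the discs of Section \ref{sec:open}. By adding a small monomial to $P_{1}$, we can give $P$ any sufficiently large degree $d$. Let $\mathcal{U}$ be a small neighborhood of $(P,\delta_{0})$ among pairs of degree $d$. By Proposition \ref{prop:robust}, every map in $\mathcal{U}$ has a tangency that unfolds in $\mathcal{U}$. Theorems \ref{thm:typical} and \ref{thm:dichotomy} complete the proof.
\qed

\medskip
\noindent\textbf{Proof of Corollary \ref{cor:fatou}.}
Take $\delta_{0}=\mu_{1}\mu_{2}$, and choose $\ell$ with $\ell(2)=2+2\delta_{0}$ and $\ell'=\mu_{1}+\mu_{2}$. For $P$ as in \eqref{eq:runge}, the point $(2,2)$ is fixed by $f_{P,\delta_{0}}$ and has multipliers $\mu_{1},\mu_{2}$. The tangencies of Proposition \ref{prop:robust} unfold within the family parametrized by $P_{1}$. By Theorem \ref{thm:typical}, this family contains densely folded maps.

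For (i), take $|\mu_{1}|,|\mu_{2}|<1$ and let $\Omega$ be the basin. Then $\overline\Omega\subset K^{+}$ and $\partial\Omega=J^{+}$ by (F2), so Theorem \ref{thm:dichotomy} applies. For (ii), take $\mu_{1}=1$ and $|\mu_{2}|<1$ to get a nowhere laminated example. Quadratic maps with a fixed point of multiplier $1$ and sufficiently small Jacobian have laminated $J^{+}$ by \cite[Theorems 1.1 and 1.3]{RT}.
\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:nonres}.}
Pass to an iterate which fixes $p$ and $q$. The two multipliers are replaced by powers. These still generate a dense subgroup, because the connected group $\C^{*}$ has no proper closed subgroup of finite index. Apply Proposition \ref{prop:nonres} to this iterate, and then to its inverse, with the roles of $p$ and $q$ exchanged.
\qed

\medskip
For the last theorem we need to know that the hypothesis of Theorem \ref{thm:nonres} is usually satisfied.

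\begin{lemma}\label{lemma:dense}
Let $s$ and $u$ be holomorphic functions on a connected complex manifold, with $0<|s|<1<|u|$. If $\log|s|/\log|u|$ is not constant, then at almost every point $s$ and $u$ generate a dense subgroup of $\C^{*}$.
\end{lemma}
\begin{proof}
We work in a ball, with fixed branches of $\log s$ and $\log u$. If the group is not dense at some point, it lies in the kernel of a non-trivial character
\[
z\mapsto e^{i(\tau\log|z|+k\arg z)},\qquad \tau\in\R,\quad k\in\Z.
\]
At that point there are integers $m$ and $l$ such that
\[
k\log s-2\pi im=(k-i\tau)\log|s|,\qquad k\log u-2\pi il=(k-i\tau)\log|u|\neq0.
\]
So the meromorphic function $(k\log s-2\pi im)/(k\log u-2\pi il)$ agrees there with $\log|s|/\log|u|$. Suppose that, for one triple $(k,l,m)$, this happens on a set of positive measure. By real analyticity the two functions then agree identically. A real-valued meromorphic function is constant, which contradicts the hypothesis.
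\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:generic}.}
We use two results of Dujardin \cite[Theorems B.1 and B.2]{Du2}. First, every neighborhood of a map in $X$ with a homoclinic tangency contains a hypersurface along which a homoclinic tangency persists, and along which $\log|u|/\log|s|$ is not constant, where $s$ and $u$ are the multipliers of the corresponding saddle. Second, such a family is not weakly $J^{*}$-stable if it is dissipative.

By the first result, Lemma \ref{lemma:dense} and Theorem \ref{thm:nonres}, densely folded maps are dense in the closure of the set of maps with a homoclinic tangency. By Lemma \ref{lemma:Gdelta}, they are residual in it.

In the region $|\mathrm{Jac}|<d^{-2}$, the two results together show that this closure is contained in the bifurcation locus. Conversely, by the main theorem of \cite{DL}, homoclinic tangencies are dense in the bifurcation locus in that region. So the two sets coincide there.
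\qed

\section{Conclusions}

Discs fill $J^{+}$ in the sense of measure for every H\'enon map. We have shown that they can miss a residual subset of $J^{+}$, and that this is the typical behavior in the presence of tangencies, both for Lebesgue measure and for Baire category.

Several questions remain. We do not know whether there is an open set in which \emph{every} map is densely folded. Our set of positive measure lies in high degree. By Theorem \ref{thm:typical}, any quadratic Newhouse domain whose tangencies unfold would give one in degree two. Finally, Corollary \ref{cor:fatou} with $|\mu_{2}|<1$ and $\mu_{1}$ a Diophantine rotation gives maps which have a Siegel basin and a nowhere laminated Julia set. It does not decide whether a rotation basin always prevents $J^{+}$ from being laminated, which Bedford also asks in \cite{B}.

\begin{thebibliography}{BLS}

\bibitem[B]{B} E. Bedford, \emph{Dynamics of polynomial diffeomorphisms of $\C^{2}$: foliations and laminations}, arXiv:1501.01402.

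\bibitem[BD]{BD} E. Bedford, R. Dujardin, \emph{Topological and geometric hyperbolicity criteria for polynomial automorphisms of $\C^{2}$}, arXiv:2006.02088.

\bibitem[BLS]{BLS} E. Bedford, M. Lyubich, J. Smillie, \emph{Polynomial diffeomorphisms of $\C^{2}$. IV. The measure of maximal entropy and laminar currents}, Invent. Math. 112 (1993), 77--125.

\bibitem[BS1]{BS1} E. Bedford, J. Smillie, \emph{Polynomial diffeomorphisms of $\C^{2}$: currents, equilibrium measure and hyperbolicity}, Invent. Math. 103 (1991), 69--99.

\bibitem[BS2]{BS2} E. Bedford, J. Smillie, \emph{Polynomial diffeomorphisms of $\C^{2}$. II. Stable manifolds and recurrence}, J. Amer. Math. Soc. 4 (1991), 657--679.

\bibitem[BS8]{BS8} E. Bedford, J. Smillie, \emph{Polynomial diffeomorphisms of $\C^{2}$. VIII. Quasi-expansion}, Amer. J. Math. 124 (2002), 221--271.

\bibitem[Bu1]{Bu1} G. Buzzard, \emph{Infinitely many periodic attractors for holomorphic maps of 2 variables}, Ann. of Math. 145 (1997), 389--417.

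\bibitem[Bu2]{Bu2} G. Buzzard, \emph{Nondensity of stability for polynomial automorphisms of $\C^{2}$}, Indiana Univ. Math. J. 48 (1999).

\bibitem[Du1]{Du1} R. Dujardin, \emph{A non-laminar dynamical Green current}, arXiv:1309.6656.

\bibitem[Du2]{Du2} R. Dujardin, \emph{Degenerate homoclinic bifurcations in complex dimension 2}, arXiv:2306.08160.

\bibitem[DL]{DL} R. Dujardin, M. Lyubich, \emph{Stability and bifurcations for dissipative polynomial automorphisms of $\C^{2}$}, Invent. Math. 200 (2015), 439--511.

\bibitem[FS]{FS} J. E. Forn{\ae}ss, N. Sibony, \emph{Complex dynamics in higher dimension. II}, in Modern methods in complex analysis, Ann. of Math. Stud. 137, Princeton Univ. Press, 1995.

\bibitem[FM]{FM} S. Friedland, J. Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems 9 (1989), 67--99.

\bibitem[J]{J} M. Jonsson, \emph{Holomorphic motions of hyperbolic sets}, Michigan Math. J. 45 (1998).

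\bibitem[LP]{LP} M. Lyubich, H. Peters, \emph{Structure of partially hyperbolic H\'enon maps}, J. Eur. Math. Soc. 23 (2021).

\bibitem[MY]{MY} C. G. Moreira, J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001), 45--96.

\bibitem[P]{P} J. Palis, \emph{A differentiable invariant of topological conjugacies and moduli of stability}, Ast\'erisque 51 (1978).

\bibitem[RT]{RT} R. Radu, R. Tanase, \emph{A structure theorem for semi-parabolic H\'enon maps}, arXiv:1411.3824.

\bibitem[Sh]{Sh} M. Shub, \emph{Global stability of dynamical systems}, Springer, 1987.

\bibitem[U]{U} S. Ushiki, \emph{Sur les liaisons-cols des syst\`emes dynamiques analytiques}, C. R. Acad. Sci. Paris 291 (1980).

\bibitem[W]{W} J. Wermer, \emph{Polynomially convex hulls and analyticity}, Ark. Mat. 20 (1982), 129--135.

\end{thebibliography}

\end{document}
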